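\documentclass[a4paper]{article}
\usepackage{theorem,amsmath,amssymb}
\theoremstyle{change}
\newcommand{\A}{{\mathbb A}}\newcommand{\Q}{{\mathbb Q}}\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}\newcommand{\C}{{\mathbb C}}
\newcommand{\GL}{{\rm GL}}\newcommand{\U}{{\rm U}}\newcommand{\SSp}{{\rm Sp}}
\newcommand{\q}{{\mathfrak q}}\newcommand{\s}{{\mathfrak s}}\newcommand{\so}{{\mathfrak{so}}}
\newcommand{\OO}{{\mathcal O}}\newcommand{\LL}{{\mathcal L}}
\newcommand{\VV}{{\mathcal V}}\newcommand{\PP}{{\mathcal P}}
\newcommand{\pr}{{\rm pr}}\newcommand{\mass}{{\rm mass}}\newcommand{\vol}{{\rm vol}}
\newcommand{\diag}{{\rm diag}}\newcommand{\Sym}{{\rm Sym}}\newcommand{\End}{{\rm End}}
\newcommand{\avg}{\mathop{\rm avg}}
\newcommand{\qed}{\hspace*{\fill}\rule{1ex}{1ex}}
\newtheorem{lemma}{Lemma.}[section]
\newtheorem{theorem}[lemma]{Theorem.}
\newtheorem{corollary}[lemma]{Corollary.}
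\newtheorem{proposition}[lemma]{Proposition.}
\newtheorem{definition}[lemma]{Definition.}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}
{\bf\Large Subconvexity in the discriminant aspect for $\U(n)\times\U(n-1)$}

\vspace{4ex}
\begin{minipage}{80ex}
\small{\sc Abstract.} Let $n\geq4$ be even. We prove a subconvex bound for central values of conjugate self-dual $L$-functions on $\GL(n)\times\GL(n-1)$ over an imaginary quadratic field whose discriminant tends to infinity. Both representations may vary with the field, with bounded conductors and bounded interlacing weights. The bound comes from a power saving for periods on definite unitary groups. It applies to class group twists of arbitrarily large degree, and to $L$-functions involving vector-valued Siegel modular forms. The small split primes we need are supplied by the recent zero-free half-plane for Dirichlet $L$-functions. Without that input, the results hold for all but $O(Y^\varepsilon)$ discriminants up to $Y$.
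\end{minipage}
\end{center}

\section{Introduction}
A global Bessel model of a holomorphic Siegel cusp form $\mathbf F$ of degree $2$ depends on an imaginary quadratic field $E=\Q(\sqrt{-D})$ and a character $\Lambda$. Pitale and Schmidt \cite{PS} determined which characters are allowed at the archimedean place, and used the models attached to ideal class characters to study $L$-functions. By \cite{FM}, the square of a Bessel period is essentially the central value of the spinor $L$-function twisted by $\Lambda$. One is thus led to ask how large class group twists of an $L$-function can be as $D\to\infty$. For $\GL(2)$ the convexity bound was broken in \cite{I}, \cite{D}, \cite{Mi} and \cite{HM}, with well-known consequences for Heegner points; see also \cite{MV}.

In this paper we break the convexity bound in the $D$-aspect for $\GL(n)\times\GL(n-1)$, for every even $n\geq4$. Let $\Pi$ and $\Sigma$ be hermitian automorphic representations of $\GL(n,\A_E)$ and $\GL(n-1,\A_E)$ with bounded conductors and bounded interlacing weights. The conductor of $L(s,\Pi\times\Sigma^\vee)$ has size $D^{n(n-1)}$. We prove (Theorem \ref{maintheorem}) that
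$$
 L(\tfrac12,\Pi\times\Sigma^\vee)\ll D^{\frac{n(n-1)}4-\delta},\qquad\delta=\delta(n)>0.
$$
In particular this bounds $L(\frac12,\pi\times\tau\times\theta_\Lambda)$ for suitable fixed $\pi$ and $\tau$ over $\Q$, uniformly in the class group character $\Lambda$ (Corollary \ref{twistcor}). An example is the degree-$24$ $L$-function $L(s,\mathbf F\times\Sym^2f\times\theta_\Lambda)$, where $f$ is an elliptic cusp form.

Subconvex bounds for unitary groups of arbitrary rank were obtained by Nelson \cite{N} in the spectral aspect, by Marshall \cite{Ma} in the depth aspect, and by Hu and Nelson \cite{HN} in horizontal aspects. In these works the quadratic extension is fixed, and the saving comes from a place where the representations are highly ramified. In our situation there is no such place. The whole conductor is due to the field, and the groups themselves vary.

To be more specific, the central value is given by a period on a pair $H\subset G$ of definite unitary groups. For even $n$ these groups have class sets of about the same size, and the Cauchy--Schwarz inequality gives exactly the convexity bound. Modulo the center, the fiber of $H$ over a lattice $L$ is a set of roughly $\sqrt D$ lines in $L$. Our main point is that these lines cannot cluster in residue classes modulo most small primes, unless $L$ is of a special type. Clustering would put many of them on a hypersurface. The degree of that hypersurface can be made bounded, and the action of the class group then forces $\sqrt{-D}$ into a proper Lie subalgebra of small height. We show separately that a tempered form has little mass on such lattices. A spectral gap then yields a power saving for the period (Theorem \ref{periodtheorem}).

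Several tools are adapted from elsewhere. The passage from clustering to a hypersurface is the inverse sieve argument of Walsh \cite{W}. The reduction of the degree uses the determinant method of \cite{BoP} in the $p$-adic form of Heath-Brown \cite{HB}. Spreading mass by Hecke operators goes back to \cite{BL}, and the final averaging over a torus is the device of Venkatesh \cite{V}. The center of $H$ also plays a key role in \cite{N}.

As in \cite{DFI}, the argument requires small split primes. We isolate this requirement as condition (S) in Sect.\ \ref{fieldsec}. It holds for all large $D$ by the zero-free half-plane in the preprint \cite{OAI}, which is used nowhere else. We do not compute $\delta$. We also do not treat odd $n$ or Eisenstein series, so the degree-$8$ $L$-function $L(s,\mathbf F\times\theta_\Lambda)$ by itself is not covered.

Section \ref{prelimsec} introduces the groups and lattices. Special lattices are studied in Sect.\ \ref{specialsec} and the remaining ones in Sect.\ \ref{genericsec}. The period bound is proved in Sect.\ \ref{periodsec} and applied to $L$-functions in Sect.\ \ref{applicationsec}.

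\section{Definitions and preliminaries}\label{prelimsec}
\subsection{The field and its split primes}\label{fieldsec}
Fix an even integer $n\geq4$ and a bound $B\geq1$, and put $n'=2n-2$. Let $E$ be the imaginary quadratic field of discriminant $-D$, with ring of integers $\OO$, class number $h$ and quadratic character $\chi$. We assume throughout that $D$ is large. Implied constants may depend on $n$, $B$, $\varepsilon$ and the exponents chosen along the way. The exponents themselves, including those written $O(1)$, never depend on $B$.

Let $\PP(X)$ be the set of primes in $[X,2X]$ that split in $E$, and let $\PP^+(X)$ be the set of prime ideals above them. We will use these sets only for finitely many powers $X=D^\eta\leq D$, with exponents depending on $n$. Let $\eta_*=\eta_*(n)>0$ be the smallest of them. Our standing assumption is
\begin{equation}\tag{S}
 |\PP(X)|\geq\frac X{4\log X}\qquad\text{for }D^{\eta_*}\leq X\leq D.
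\end{equation}
The main theorem of \cite{OAI} states that Dirichlet $L$-functions have no zeros in ${\rm Re}(s)>7/8$. By the explicit formula it gives $\sum_{X\leq p\leq2X}\chi(p)\log p\ll X^{7/8}\log^2(DX)$, and hence (S) for all large $D$. Independently of this, the large sieve applied to a fixed power of the same sum shows that (S) fails for only $O(Y^\varepsilon)$ values $D\leq Y$.

\subsection{Groups and lattices}\label{groupsec}
Let $V$ be a positive definite hermitian space of dimension $n$ over $E$, and write $Q(x)=\langle x,x\rangle$. Let $L_0\subset V$ be an $\OO$-lattice with $Q(L_0)\subset\Z$, and let $e\in L_0$ satisfy $Q(e)=1$. We assume that
$$
 NL_0^\#\subset L_0\qquad\text{for some even integer }N\leq B,
$$
where $L_0^\#$ is the dual for the \emph{trace} form ${\rm tr}_{E/\Q}\langle x,y\rangle$. Thus $L_0$ has bounded discriminant as a $\Z$-lattice. Put
$$
 G=\U(V),\qquad G^1={\rm SU}(V),\qquad H=\U(e^\perp),\qquad T=\U(Ee),\qquad H^+=T\times H,
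$$
and let $Z$ be the center of $G$. Let $K_p\subset G(\Q_p)$ be the stabilizer of $L_{0,p}$, and let $K=G(\R)\prod_pK_p$. For any of these groups $G'$ we write $[G']=G'(\Q)\backslash G'(\A)$ and $\mass(G')=\vol([G'])/\vol(K\cap G'(\A))$. Let $\mu$ and $\nu$ be the invariant probability measures on $[G]$ and $[H^+]$. Right translation is written $g.u$.

Let $\LL=G(\A_f)L_0$ be the genus of $L_0$. For $L\in\LL$ let $\VV(L)$ be the set of $E$-lines $\ell\subset V$ such that
$$
 (L,\ell)=(\gamma gL_0,\gamma Ee)\qquad\text{for some }\gamma\in G(\Q),\ g\in H^+(\A_f).
$$
Functions of $L$, or of pairs $(L,\ell)$, are always understood to be $G(\Q)$-invariant. They define functions on $[G]$, resp.\ $[H^+]$, via $g\mapsto gL_0$, resp.\ $g\mapsto(gL_0,Ee)$.

Let $\mathcal C$ be the quotient of $Z(\Q)\backslash Z(\A_f)$ by the maximal compact subgroup of $Z(\A_f)$. It is the group of squares in the class group, so $hD^{-\varepsilon}\ll|\mathcal C|\leq h$.

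Suppose that $p\mid D$ and $p\nmid N$, and put $\varpi=\sqrt{-D}$. Then $\varpi\langle\,,\rangle$ is unimodular and skew-hermitian on $L_{0,p}$. Hence
\begin{equation}\label{planeseq}
 L_{0,p}=L^{(0)}\perp L^{(1)}\perp\dots\perp L^{(n/2-1)},
\end{equation}
where each $L^{(i)}$ is spanned by two isotropic vectors with product $\varpi^{-1}$. Since $e$ is primitive, we may assume $e\in L^{(0)}$. The groups $K_p$ and $K_p\cap H(\Q_p)$ are special parahoric subgroups, with reductive quotients $\SSp(n)$ and $\SSp(n-2)$. For $p\nmid ND$ both are hyperspecial.

\begin{lemma}\label{masslemma}
 \begin{enumerate}
  \item Both $\mass(G)$ and $\mass(H)$ are $D^{n(n-1)/4+o(1)}$.
  \item Every $\ell\in\VV(L)$ contains a vector $v\in zL$ with $Q(v)=1$, for some $z\in Z(\A_f)$. Each class in $\mathcal C$ accounts for $O(1)$ lines. In particular $|\VV(L)|\ll h$.
  \item For every function $f\geq0$ of pairs,
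   \begin{equation}\label{unfoldeq}
    \int f\,d\nu\ll\frac{D^\varepsilon}h\int\sum_{\ell\in\VV(L)}f(L,\ell)\,d\mu(L).
   \end{equation}
 \end{enumerate}
\end{lemma}
{\bf Proof:} i) By the mass formula \cite{GHY} and the local description above, the mass in rank $r\in\{n,n-1\}$ is $D^{o(1)}\prod_{j=1}^r|L(1-j,\chi^j)|$. The primes dividing $N$ contribute a bounded factor, as there are only finitely many local possibilities. The $j$-th factor is constant for even $j$ and is $D^{j-1/2+o(1)}$ for odd $j$. The exponents add up to $n(n-1)/4$.

ii) If $g=(t,g')\in T(\A_f)\times H(\A_f)$, then $e\in zgL_0$, where $z$ is the scalar $t^{-1}$. An integral positive definite lattice of rank $2n$ has $O(1)$ vectors with $Q(v)=1$. Changing $z$ within its class does not change the lines they span.

iii) The sum of $f(L,\ell)/|{\rm Aut}(L,\ell)|$ over the $G(\Q)$-classes of pairs equals $\mass(H^+)\int f\,d\nu$. It also equals $\mass(G)\int\sum_\ell f\,d\mu$. Now use i) and $\mass(H^+)\gg|\mathcal C|\,\mass(H)$.\qed

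\medskip
The same count of orbits shows that, for a function $f\geq0$ on $\LL\times\LL$,
\begin{equation}\label{transporteq}
 \int\sum_Mf(L,M)\,d\mu(L)=\int\sum_Lf(L,M)\,d\mu(M).
\end{equation}

\subsection{Hecke operators}
Let $q=\q\bar\q$ be a split prime not dividing $N$. Then $V_q=V_\q\oplus V_{\bar\q}$ and $G(\Q_q)=\GL(V_\q)$. For $L\in\LL$ the lattice $L_{\bar\q}$ is dual to $L_\q$. A member of $\LL$ that agrees with $L$ away from $q$ is therefore given by an arbitrary lattice in $V_\q$. Let $T_\q$ be the operator that averages over the lattices containing $L_\q$ with index $q$.

The \emph{reduction modulo $q$} of a line $\ell$ is the point it defines in $\mathbb P(L/\q L)\times\mathbb P(L/\bar\q L)$. This set has $\asymp q^{n'}$ elements. We may also view the reduction as the pair formed by the images of $\ell$ and $\ell^\perp$ in $L/\q L$.

Let $z_\q\in Z(\Q_q)$ act on $V_\q$ by $q^{-1}$. Let $t_\q\in T(\Q_q)$ act on the $\q$-component of $e$ by $q^{-1}$, so that $t_{\bar\q}=t_\q^{-1}$. Right translation by $t_\q$ on $[H^+]$ replaces $L_\q$ by $L_\q+q^{-1}(L_\q\cap\ell_\q)$. This lattice depends only on the reduction of $\ell$.

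Let $\pr$ be the orthogonal projection of $L^2([G])$ onto the $G^1(\A)$-invariant functions. It averages over the fibers of the determinant and commutes with right translations. By strong approximation, its kernel has no non-zero $G^1(\Q_q)$-invariant vector. Since $n\geq3$, the uniform bound for matrix coefficients in \cite{Oh} gives
\begin{equation}\label{gapeq}
 |\langle g.u,u'\rangle|\leq2q^{-1/2}\|u\|\,\|u'\|
\end{equation}
for $K_q$-invariant $u,u'\in\ker(\pr)$ and $g\in G(\Q_q)\setminus Z(\Q_q)K_q$.

\subsection{Sizes and heights}\label{heightsec}
By reduction theory, each $L\in\LL$ has a $\Z$-basis whose Gram matrix has entries $O(1)$. We fix one and call it the reduced basis. The \emph{size} of a rational number is the maximum of the absolute values of its numerator and denominator. The size of an element of $E$ is that of its coordinates with respect to $1,\sqrt{-D}$. The size of a tensor \emph{relative to $L$} is the largest size of its coordinates in the reduced basis. We will use the following facts without comment.
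\begin{itemize}
 \item Linear algebra in bounded dimension turns data of size $Y$ into data of size $Y^{O(1)}$.
 \item If $bL\subset M\subset b^{-1}L$ with $M\in\LL$, the change of reduced bases has size $O(b)$.
 \item A non-zero element of size $Y\geq2$ is a unit at all but $O(\log(DY))$ primes.
\end{itemize}
Let $\so$ be the orthogonal Lie algebra of the $2n$-dimensional quadratic space $(V,Q)$ over $\Q$. Multiplication by $\sqrt{-D}$ is an element $J\in\so$ of size $O(\sqrt D)$. A \emph{$J$-algebra} is a Lie subalgebra $\s\subset\so$ containing $J$. Its \emph{height} ${\rm ht}_L(\s)$ is the discriminant of the lattice $\s\cap\End_\Z(L)$ for the form $-{\rm tr}(AA')$. By reduction theory, the height and the least size of a basis of $\s$ are bounded by powers of each other.

Since $Z$ is connected with Lie algebra $\Q J$, each group $Z(\Q_p)$ acts on $\s\otimes\Q_p$ by isometries. Hence
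\begin{equation}\label{centralheighteq}
 {\rm ht}_{zL}(\s)={\rm ht}_L(\s)\qquad\text{for }z\in Z(\A_f).
\end{equation}
\begin{definition}
 A lattice $L\in\LL$ is \emph{$Y$-special} if there is a $J$-algebra $\s\neq\so$ with ${\rm ht}_L(\s)\leq Y$.
\end{definition}

\section{Special lattices}\label{specialsec}
In Sections \ref{specialsec} and \ref{periodsec}, $\Phi$ denotes an automorphic form on $[G]$ with the following properties.
\begin{enumerate}
 \item[($\Phi1$)] $\|\Phi\|=1$, and the $K$-translates of $\Phi$ span a space of dimension at most $B$.
 \item[($\Phi2$)] $\Phi$ lies in an irreducible automorphic representation. At every split prime $q\nmid N$, this representation is tempered and $\Phi$ is $K_q$-invariant.
\end{enumerate}
Put $F(gL_0)=\max_{k\in K}|\Phi(gk)|$. This function is $Z(\A)$-invariant. A function in a $d$-dimensional right invariant space on a compact group satisfies
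\begin{equation}\label{supeq}
 \|\cdot\|_\infty^2\leq d\,\|\cdot\|_2^2.
\end{equation}
Hence $\int F^2d\mu\leq B$. By a \emph{majorant} we mean a function $m\geq1$ on $[G]$ that is invariant under $KZ(\A)G^1(\A)$ and satisfies $\int m\,d\mu\ll1$.

\subsection{A local inequality}
Let $x\subset L/\q L$ be a subspace of dimension $r\in\{1,2\}$. Let $S_k(L,x)$ be the set of lattices obtained from $L$ by replacing $L_\q$ with $L_\q+q^{-k}\tilde x$, where $\tilde x$ is a direct summand of $L_\q$ lifting $x$. It has $q^{(k-1)r(n-r)}$ elements.

\begin{lemma}\label{sectorlemma}
 Let $W$ be $F^2$ or a majorant. Then, for all $L$, $\q$ and $x$,
 \begin{equation}\label{sectoreq}
  W(L)\ll q^{r(n-r)}\sum_{k=1}^{n!}\ \sum_{M\in S_k(L,x)}W(M).
 \end{equation}
\end{lemma}
{\bf Proof:} A majorant takes the same value at $M\in S_n(L,x)$ as at $z_\q^rL$, and hence as at $L$. So let $W=F^2$, and let $gL_0=L$.

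Choose a basis of $L_{0,\q}$ whose first $r$ vectors lift $g^{-1}x$. Let $I$ be the corresponding Iwahori subgroup, and $a=\diag(q^{-1}1_r,1_{n-r})$. The space of $I$-fixed vectors in the local representation at $q$ has dimension $n!$. Consider on it the operator $Au=\int_I(ia).u\,di$. By the Iwahori factorization, $A^k$ is the same operator with $a^k$ in place of $a$. Moreover, $A$ corresponds to the action of $a$ on a Jacquet module; see \cite{Cs}. The local representation is a unitary principal series, so all eigenvalues of $A$ have absolute value $q^{-r(n-r)/2}$. The Cayley--Hamilton theorem gives
$$
 \Phi=\sum_{k=1}^{n!}c_k\,q^{kr(n-r)/2}A^k\Phi,\qquad c_k\ll1.
$$
As $i$ runs through $I$, the lattice $gia^kL_0$ runs uniformly through $S_k(L,x)$. Hence $|A^k\Phi(g)|^2$ is at most the average of $F^2$ over $S_k(L,x)$, and (\ref{sectoreq}) follows.\qed

\subsection{Non-concentration}
\begin{proposition}\label{specialprop}
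 There is $\rho=\rho(n)>0$ such that every $W\geq0$ satisfying (\ref{sectoreq}) has
 $$
  \int_{L\ D^\rho\text{-special}}W\,d\mu\ll D^{-\rho}\int W\,d\mu.
 $$
\end{proposition}
{\bf Proof:} Let $\mathcal S_j(Y)$ be the set of $L$ admitting a $J$-algebra of dimension at most $j$ and height at most $Y$. We prove the assertion for $\mathcal S_j$ by induction on $j<\dim\so$. The set $\mathcal S_0(Y)$ is empty. Assume that $\rho'$ works for $j-1$. Let $Y=D^\rho$ with $\rho$ small in terms of $\rho'$ and $n$. It is enough to treat $\mathcal T=\mathcal S_j(Y)\setminus\mathcal S_{j-1}(D^{\rho'})$.

For $L\in\mathcal T$ let $\s_L$ be a $J$-algebra of dimension $j$ and height at most $Y$. It is the only one of dimension $j$ and height $Y^{O(1)}$, because the intersection with another would put $L$ in $\mathcal S_{j-1}(D^{\rho'})$. We consider the lattices
\begin{equation}\label{leadseq}
 M\in S_k(L,x),\qquad L\in\mathcal T,\quad\q\in\PP^+(Y^2),\quad k\leq n!.
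\end{equation}
By this uniqueness, $M$ determines $\s_L$.

For each $L$ we will choose $r\in\{1,2\}$ and a set of \emph{admissible} pairs $(\q,x)$, in a $G(\Q)$-equivariant way, such that the following hold.
\begin{enumerate}
 \item[(a)] For all but $O(\log D)$ ideals $\q$, at least half of the $r$-dimensional subspaces $x$ are admissible.
 \item[(b)] Each $M$ arises in (\ref{leadseq}) from $O(\log D)$ tuples $(L,\q,x,k)$ with $(\q,x)$ admissible.
\end{enumerate}
Granting this, sum (\ref{sectoreq}) over the admissible pairs, integrate over $\mathcal T$ and apply (\ref{transporteq}). We get $|\PP(Y^2)|\int_{\mathcal T}W\,d\mu\ll\log D\int W\,d\mu$. By (S), this completes the induction.

Let $P$ be the orthogonal projector of $\End_\Q(V)$ onto $\s=\s_L$. Over $E$, the group $G$ becomes $\GL(n)$, and $V\otimes_\Q E$ becomes the sum of the standard representation and its dual. So we may regard $P$ as a tensor for $\GL(n)$. Take an $E$-basis of $V$ from the reduced basis of $L$. The coordinates of $P$ then have size $D^{O(1)}$. For all but $O(\log D)$ ideals $\q$, they are $\q$-integral and the basis spans $L_\q$.

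For a tensor of this type over any field, call a line $x$ \emph{exceptional} if, over the algebraic closure, there is a basis with first vector in $x$ in which the tensor has no component of negative weight for one of
$$
 \lambda_1(c)=\diag(c,1,\dots,1),\qquad\lambda_2(c)=\diag(c,1,\dots,1,c^{-1}).
$$
This is a closed condition on the flag defined by the basis. Since the flag variety is proper over $\Z$, the exceptional lines are cut out by finitely many forms whose coefficients are universal integer polynomials in the tensor.

\medskip\noindent
\emph{Case 1: some complex line is not exceptional for $P$.} Take $r=1$. Call $(\q,x)$ admissible if $P$ is integral for $L_q$ and $x$ is not exceptional for $P$ modulo $\q$. One of the universal forms is non-zero at $P$, and it stays non-zero modulo all but $O(\log D)$ ideals. This proves (a).

Suppose that $P$ is integral for both $L_\q$ and $\lambda_i(q^{-b})L_\q$, where $b\geq1$ and $\lambda_i$ is formed with a basis of $L_\q$. Then the components of negative weight vanish modulo $\q$, so the first basis vector spans an exceptional line.

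Now let $M$ arise from an admissible pair. Taking $i=1$ shows that $P$ is not integral for $M_q$. Given $M$, this leaves $O(\log D)$ choices for $\q$. Suppose that $L\neq L'$ both lead to $M$ with the same $\q$ and $k$. Then $M_\q/L_\q$ and $M_\q/L'_\q$ are cyclic of order $q^k$. By the theory of elementary divisors, $L'_\q=\lambda_2(q^{-b})L_\q$ for some $b\geq1$, in a basis whose first vector lifts $x$. This contradicts admissibility. Since $L$ and $M$ determine $x$, we obtain (b).

\medskip\noindent
\emph{Case 2: every complex line is exceptional for $P$.} The basis exhibiting a given line as exceptional may be taken orthonormal, so that $\lambda_i(c)\in G(\R)$ for $|c|=1$. Since $P$ is real, its components of opposite weights are complex conjugate. Hence $\lambda_i$ fixes $P$.

Let $S$ be the identity component of the stabilizer of $P$ in the compact group $G(\R)$. We have shown that every complex line is the $\sqrt{-1}$-eigenspace of an element of ${\rm Lie}(S)$ with eigenvalues in $\{0,\pm\sqrt{-1}\}$. Such elements form finitely many $S$-conjugacy classes. So $S$ has finitely many orbits on $\mathbb P^{n-1}(\C)$. They are closed, and therefore $S$ is transitive. As $J\in\s$, the group $S$ contains the scalars, and it is transitive on the unit sphere. By the classification of such groups \cite{MS}, $S$ is either $\U(n)$ or the product of the scalars and a compact symplectic group ${\rm USp}(n)$.

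Suppose $S=\U(n)$. Under this group, $\so\otimes\R=\R J\oplus\mathfrak{su}(n)\oplus\bigwedge^2\C^n$ is a sum of inequivalent irreducible representations, and the last summand generates the Lie algebra. Hence $\s\otimes\R$ is $\R J$ or $\mathfrak u(n)$. The center of $\s$ is then $\Q J$, which gives ${\rm ht}_L(\Q J)\leq Y^{O(1)}$. But $aJ$ preserves $L$ only if $2a\in\Z$, so ${\rm ht}_L(\Q J)\gg D$. This is a contradiction for small $\rho$.

We are thus in the symplectic case. The Lie algebra of $S$ is defined over $\Q$ by equations of size $D^{O(1)}$. Its derived algebra fixes an $E$-bilinear symplectic form $\omega$ on $V$, which is unique up to scalars and can be taken of size $D^{O(1)}$. Take $r=2$. Call $(\q,x)$ admissible if a multiple of $\omega$ is unimodular on $L_\q$ and $x$ is non-degenerate for its reduction. Then (a) is clear.

For an admissible pair, normalize $\omega$ to be unimodular on $L_\q$. Then $M_\q=q^{-k}\tilde x\oplus\tilde x^\perp$, and its $\omega$-dual is $M_\q^*=q^k\tilde x\oplus\tilde x^\perp$. As $n\geq4$, no multiple of $\omega$ is unimodular on $M_\q$. Given $M$, this leaves $O(\log D)$ choices for $\q$. Given also $\q$ and $k$, the normalization of $\omega$ is fixed by its discriminant on $M_\q$, and $L_\q=q^kM_\q+M_\q^*$. This proves (b).\qed

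\medskip
We fix this $\rho$. From now on \emph{special} means $D^\rho$-special, and all other lattices in $\LL$ are called \emph{generic}.

\section{Generic lattices}\label{genericsec}
Throughout this section $L$ is a generic lattice.

\subsection{Hypersurfaces of bounded degree}
\begin{lemma}\label{boundeddegreelemma}
 For every $d\geq1$ there is $\delta=\delta(n,d)>0$ such that a non-zero form $f$ of degree $d$ on the $\Q$-vector space $V$ vanishes identically on at most $hD^{-\delta}$ lines of $\VV(L)$.
\end{lemma}
{\bf Proof:} In this proof, exponents may depend on $d$. Suppose the assertion fails for a small $\delta$. Let $\Omega$ be the set of $v\in V$ with $Q(v)=1$ such that $f$ vanishes on $Ev$. By Lemma \ref{masslemma} ii), the classes $z$ with $zL\cap\Omega\neq\emptyset$ have density $\gg D^{-\delta}$ in $\mathcal C$. Put
$$
 U(z,Y)=\text{$\Q$-span of }\{v^d:\ v\in\Omega,\ bv\in zL\text{ for some integer }1\leq b\leq Y\}\subset\Sym^d_\Q(V).
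$$
This space increases with $Y$, and its dimension depends on $z$ only through the class in $\mathcal C$. It is a proper subspace, since $f$ annihilates it. For some $C=C(n,d)\geq1$ and all $Y\geq D^{2\delta}$, the orthogonal projector onto $U(z,Y)$ has size less than $Y^C$ relative to $zL$.

Let $Y_0=D^{2\delta}$ and $Y_{k+1}=4Y_k^{2C+1}$. For each $z$ we have $U(z,Y_k)=U(z,Y_{k+1})$ for some $k\leq\dim\Sym^d_\Q(V)$. Hence there are a bounded $k$ and a set $\mathcal A\subset\mathcal C$ of density $\gg D^{-\delta}$ such that, with $Y=Y_k$ and $X=Y^C$,
$$
 U(z,Y)=U(z,4X^2Y)\neq0\qquad\text{for }z\in\mathcal A.
$$
Averaging over $\mathcal C$ and using (S), we find $z$ such that $zz_\q\in\mathcal A$ for $\gg D^\delta/\log D$ ideals $\q\in\PP^+(X)$. For any two of these ideals,
$$
 U(zz_\q,Y)\subset U(zz_{\q'},4X^2Y)=U(zz_{\q'},Y).
$$
So the spaces $U(zz_\q,Y)$ all equal one space $U$. Let $P$ be the orthogonal projector onto $U$. Relative to $zz_\q L$ its size is less than $q$, so it is integral at $q$ for this lattice.

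Decompose $P=\sum_jP_j$ over $E$, where $u\in Z$ acts on $P_j$ by $u^j$. Relative to $zL$, the $P_j$ have size $D^{O(1)}$. The integrality just noted says that $z_\q^{-1}P=\sum_jq^jP_j$ is integral for $(zL)_q$. This lattice is the sum of its $\q$- and $\bar\q$-components, so each term is integral. Thus for $j<0$ the coordinates of $P_j$ are divisible by all our ideals $\q$. There are too many of them, and therefore $P_j=0$. By Galois conjugation, $P_j=0$ for $j>0$ as well.

It follows that $\s=\{A\in\so:AU\subset U\}$ is a $J$-algebra. It is proper, because $U$ contains some $v^d$ with $Q(v)=1$, and the $d$-th powers of all unit vectors span $\Sym^d(V\otimes\R)$. Its height relative to $zz_\q L$ is $Y^{O(1)}=D^{O(\delta)}$. By (\ref{centralheighteq}), $L$ is special if $\delta$ is small enough. This is a contradiction.\qed

\subsection{Hypersurfaces of arbitrary degree}
Take an $E$-basis of $V$ from the reduced basis of $L$. Its $\OO$-span has index $D^{O(1)}$ in $L$. For $\ell\in\VV(L)$, the binary lattice $L\cap\ell$ has discriminant at most $D$. Hence $\ell$ is spanned by a vector with coordinates $x\in\OO^n$ of size $D^{O(1)}$. Define
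$$
 \mathbf y(x)=(y_0,\dots,y_{n'})\in\Z^{n'+1},
$$
where $y_0=x_n\bar x_n$, and the other entries are the coordinates of $x_1\bar x_n,\dots,x_{n-1}\bar x_n$ in the basis $1,(D+\sqrt{-D})/2$ of $\OO$. We have $\mathbf y(\alpha x)=\alpha\bar\alpha\,\mathbf y(x)$. If $f$ is a non-zero form of degree $d$ in $n'+1$ variables, then $f\circ\mathbf y$ is a non-zero form of degree $2d$ on $V$. We fix one $x$ for each $\ell$ and write $\mathbf y(\ell)=\mathbf y(x)$.

\begin{proposition}\label{anydegreeprop}
 There are $\delta_1,C_1>0$, depending only on $n$, such that a non-zero form $f\in\Q[y_0,\dots,y_{n'}]$ of any degree $\Delta\geq1$ vanishes at $\mathbf y(\ell)$ for $\ll\Delta^{C_1}hD^{-\delta_1}$ lines $\ell\in\VV(L)$.
\end{proposition}
{\bf Proof:} Lemma \ref{boundeddegreelemma} disposes of the lines with $y_0=0$. On the others we use the affine coordinates $w_i=y_i/y_0$. We prove the bound for non-zero polynomials $f\in\Q[w_1,\dots,w_r]$ by induction on $r$. For $r=0$ there are no zeros. Assume the bound for $r-1$, with saving $D^{-\delta'}$. Put $\kappa=\delta'/(2r+2)$, and let $d$ be large in terms of $\kappa$ and $n$.

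At the cost of a factor $\Delta$ we may assume that $f$ is irreducible. We may also assume that it involves $w_r$ and, by Lemma \ref{boundeddegreelemma}, that $\Delta>d$. Let $\mathcal Z$ be the set of zeros of $f$ of the form $(w_1(\ell),\dots,w_r(\ell))$. We claim that $\mathcal Z$ is covered by the zero sets of $\ll\Delta^{O(1)}D^{\delta'/2}$ polynomials $g$ that are prime to $f$ and have degree at most $\Delta$. This suffices. Indeed, the resultant of $f$ and $g$ with respect to $w_r$ is a non-zero polynomial of degree $\ll\Delta^2$ in $r-1$ variables, and the induction hypothesis then gives the saving $D^{-\delta'/2}$.

If a polynomial of degree at most $\Delta$ that is not a multiple of $f$ vanishes on $\mathcal Z$, the claim is clear. Otherwise $\mathcal Z$ determines $f$ up to a scalar. By Cramer's rule we may then assume that $f$ has integer coefficients bounded by $\exp(\Delta^{O(1)}\log D)$. The points where $f_r=\partial f/\partial w_r$ vanishes are covered by $g=f_r$. At any other point of $\mathcal Z$, the non-zero integer $y_0^\Delta f_r(w)$ has $\ll\Delta^{O(1)}\log D$ prime factors. So there is a prime $p\in[Y,2Y]$ not dividing it, where $Y=\Delta^{O(1)}D^\kappa$. Sort these points by $p$ and by their residue class modulo $p$. This gives $\ll Y^{r+1}$ classes. It remains to find, for each class, a non-zero polynomial of degree at most $d$ vanishing on it.

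Let $w^0$ be a point of the class. By Hensel's lemma, on this class $w_r$ is a power series over $\Z_p$ in the quantities $w_i-w_i^0\in p\Z_p$, $i<r$. If $r=1$, the class is a single point and we are done. Let $r\geq2$ and $R=\binom{d+r}r$. Form the determinant of the $R$ monomials of degree at most $d$, evaluated at any $R$ points of the class. When we expand it in power series, only terms with $R$ distinct monomials in $r-1$ variables survive. Its $p$-adic valuation is therefore $\gg_rR^{r/(r-1)}$.

After multiplying each row by the $p$-adic unit $y_0^d$, the determinant is an integer of absolute value at most $R!\,D^{O(dR)}$, where the constant in the exponent depends only on $n$. Now $p\geq D^\kappa$, and $R^{1/(r-1)}/d\to\infty$ as $d\to\infty$. So the determinant vanishes for our choice of $d$. The monomials are thus linearly dependent on the class, as required.\qed

\subsection{Distribution modulo primes}
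Let $\Omega\subset\VV(L)$. We call a pair $(\ell,q)\in\Omega\times\PP(X)$ \emph{crowded in $\Omega$} if more than $|\Omega|X^{1/8-n'}$ lines of $\Omega$ have the same reduction modulo $q$ as $\ell$. Put $c=1/(32n')$.

\begin{proposition}\label{sieveprop}
 There is $\eta_0=\eta_0(n)>0$ with the following property. Let $X=D^\eta$ with a fixed $0<\eta\leq\eta_0$, and let $|\Omega|\geq hX^{-n'-1}$. Then the proportion of crowded pairs in $\Omega\times\PP(X)$ is $\ll X^{-c}$.
\end{proposition}
{\bf Proof:} Choose $R=\lceil X^{n'-1/16}\rceil$ lines of $\Omega$ independently at random. A given crowded residue class is missed with probability at most $\exp(-X^{1/16})$. There are $\ll X^{n'+1}$ such classes for all $q$ together. So we can fix a sample that meets all of them.

Choose $\Delta\ll X^{1-2c}$ such that there are at least $2R$ monomials of degree $\Delta$ in $n'+1$ variables. By Siegel's lemma there is a non-zero form $f$ of degree $\Delta$, with integer coefficients of size $D^{O(\Delta)}$, such that $f\circ\mathbf y$ vanishes on every line of the sample.

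Let $(\ell,q)$ be crowded. Apart from $O(\log D)$ primes, $L_q$ is the $\OO_q$-span of our basis. The vector $x$ chosen on $\ell$ is then congruent modulo $q$ to an integral vector on a line of the sample. Hence $q$ divides $f(\mathbf y(\ell))$. This integer has size $D^{O(\Delta)}$, so it is either zero or has $\ll\Delta\log D$ prime factors. By Proposition \ref{anydegreeprop}, the number of crowded pairs is
$$
 \ll|\Omega|\,\Delta\log D+|\PP(X)|\,\Delta^{C_1}hD^{-\delta_1}.
$$
By (S), their proportion is $\ll X^{-2c}\log^2D+X^{C_1+n'+1}D^{-\delta_1}$. This is $\ll X^{-c}$ if $\eta_0$ is small.\qed

\medskip
Call $(\ell,q)$ \emph{bad} if it is crowded in $\VV(L)$. Call $(\ell,q,q')$ \emph{bad} if $q=q'$, or $(\ell,q)$ is bad, or $(\ell,q')$ is crowded in the set of lines of $\VV(L)$ congruent to $\ell$ modulo $q$. All other pairs and triples are \emph{good}.

\begin{corollary}\label{sievecor}
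 Let $X$ be as in Proposition \ref{sieveprop}.
 \begin{enumerate}
  \item There are $\ll h|\PP(X)|X^{-c}$ bad pairs. If $(\ell,q)$ is good, then $\ll hX^{1/8-n'}$ lines of $\VV(L)$ are congruent to $\ell$ modulo $q$.
  \item There are $\ll h|\PP(X)|^2X^{-c}$ bad triples. If $(\ell,q,q')$ is good, then $\ll hX^{1/4-2n'}$ lines of $\VV(L)$ are congruent to $\ell$ modulo both $q$ and $q'$.
 \end{enumerate}
\end{corollary}
{\bf Proof:} Apply Proposition \ref{sieveprop} to $\VV(L)$ and to its residue classes modulo $q$. For each $q$, the sets that are too small for the proposition contain $\ll hX^{-1}$ lines in total.\qed

\section{The period bound}\label{periodsec}
In this section $X=D^\eta$ with $0<\eta\leq\eta_0$, and $\avg_\q$ denotes the average over $\q\in\PP^+(X)$. Norms are taken in $L^2(\mu)$ unless they carry the subscript $\nu$.

\subsection{Two estimates on $[H^+]$}
The first lemma will control the large values of $\Phi$.

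\begin{lemma}\label{smallsetlemma}
 Let $f\geq0$ be a function on $\LL$ supported on generic lattices, with $\|f\|\ll1$ and $\|\pr f\|^2\ll X^{-1}$. Then
 $$
  \big\|\avg_\q t_\q.f\big\|_\nu^2\ll D^\varepsilon X^{-c/2}.
 $$
\end{lemma}
{\bf Proof:} The left side equals $\avg_{\q,\q'}\int f\cdot(t_\q t_{\q'}.f)\,d\nu$. Split the integral according to whether $(\ell,q,q')$ is good or bad for the lattice $L$ at which the first factor is evaluated. This lattice is generic.

By (\ref{unfoldeq}) and the invariance of $\nu$, we have $\|t_\q t_{\q'}.f\|_\nu=\|f\|_\nu\ll D^\varepsilon$. By (\ref{unfoldeq}) and Corollary \ref{sievecor}, we have $\avg_{\q,\q'}\int_{\rm bad}f^2d\nu\ll D^\varepsilon X^{-c}$. The Cauchy--Schwarz inequality bounds the bad part by $D^\varepsilon X^{-c/2}$.

For fixed $L$, the second factor depends only on the reductions of $\ell$ modulo $q$ and $q'$. By Corollary \ref{sievecor}, its sum over the good $\ell$ is $\ll hX^{1/4}(T_\q T_{\q'}f)(L)$. By (\ref{unfoldeq}) and (\ref{gapeq}), the good part is
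$$
 \ll D^\varepsilon X^{1/4}\max_{q\neq q'}\langle f,T_\q T_{\q'}f\rangle\ll D^\varepsilon X^{1/4}\big(\|\pr f\|^2+X^{-1}\|f\|^2\big)\ll D^\varepsilon X^{-3/4}.
$$
This proves the lemma.\qed

\medskip
The second lemma says that $[H^+]$ is equidistributed in $[G]$.

\begin{lemma}\label{equilemma}
 Let $u$ be a continuous function on $[G]$ with $|u|\leq m$ for a majorant $m$. Assume that $u$ is $K_p$-invariant for all $p\in\PP(X)$, and that its $K$-translates span a space of dimension at most $d$. Then
 $$
  \int u\,d\nu-\int u\,d\mu\ll D^\varepsilon\big(D^{-\rho}+X^{-c}+d^{1/2}X^{-1/8}\big).
 $$
\end{lemma}
{\bf Proof:} The determinant maps both $\mu$ and $\nu$ to the Haar measure on $[\U(1)]$. So the left side is $\int u_0\,d\nu$, where $u_0=u-\pr u$. For $p\in\PP(X)$ choose a prime ideal $\mathfrak p$ above $p$, and put
$$
 a_p=\diag(p,1,\dots,1,p^{-1})\in H(\Q_p),\qquad w_p=\int_{K_p\cap H(\Q_p)}(ka_p).u_0\,dk.
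$$
Then $\int u_0\,d\nu=\int w_p\,d\nu$. Since $\det a_p=1$, we have $|w_p|\leq2m$.

We first determine the invariance of $w_p$ at $p$. It is an average over those lattices $M\subset V_{\mathfrak p}$ in relative position $(1,0,\dots,0,-1)$ to $L_{0,\mathfrak p}$ that have the form $\Z_pe\oplus M'$ with $M'\subset e^\perp$. A lattice in this relative position determines a hyperplane and a line in $L_0/\mathfrak pL_0$, namely the images of $M\cap L_{0,\mathfrak p}$ and of $pM$. It has the required form exactly when the hyperplane contains the image of $e$ and the line lies in the image of $e^\perp$. Hence $w_p$ is invariant under the stabilizer in $K_p$ of the reduction of $Ee$.

Let $w_p^*(L,x)$ be the maximum of $|w_p(g)|$ over all $g$ that carry $L_0$ to $L$ and the reduction of $Ee$ to $x$. For each $L$ there are $\asymp X^{n'}$ possible $x$. Applying (\ref{supeq}) to the part of $K$ away from $p$ gives
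$$
 \int\avg_xw_p^*(L,x)^2\,\frac{d\mu}m\leq d\,\|m^{-1/2}w_p\|^2\ll dX^{-1/2}.
$$
For the last step, note that $m^{-1/2}u_0$ lies in $\ker(\pr)$ and has norm $O(1)$. The function $m^{-1/2}w_p$ is the average of its translates corresponding to the lattices $M$. There are more than $p$ of these lattices, and (\ref{gapeq}) applies to any two distinct ones.

Now bound $\avg_p\int|w_p|\,d\nu$ by (\ref{unfoldeq}). The special lattices contribute $\ll D^{\varepsilon-\rho}$, by Proposition \ref{specialprop} applied to $m$. For generic lattices we use Corollary \ref{sievecor}. The bad pairs contribute $\ll D^\varepsilon X^{-c}$. The good pairs contribute
$$
 \ll D^\varepsilon X^{1/8}\max_p\int\avg_xw_p^*\,d\mu\ll D^\varepsilon d^{1/2}X^{-1/8},
$$
by the Cauchy--Schwarz inequality and $\int m\,d\mu\ll1$.\qed

\subsection{The main result}
\begin{theorem}\label{periodtheorem}
 There is $\delta=\delta(n)>0$ with the following property. Assume (S). Let $V$, $L_0$, $e$ be as in Sect.\ \ref{groupsec}, and let $\Phi$ satisfy ($\Phi1$) and ($\Phi2$). Then every $\varphi\in L^2([H])$ of norm one that has a central character satisfies
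 $$
  \int_{[H]}\Phi(g)\overline{\varphi(g)}\,dg\ll D^{-\delta}.
 $$
 Here $[H]$ carries its invariant probability measure.
\end{theorem}
{\bf Proof:} For a character $\xi$ of $[T]$ and $u\in L^2(\nu)$, put $u^\xi(g)=\int_{[T]}u(tg)\xi(t)\,dt$. The center of $H$ is contained in $ZT$, and $\Phi$ has a central character. So, for a suitable $\xi$, the period is unchanged when $\Phi$ is replaced by $\Phi^\xi$. Since $|\Phi^\xi|$ is $T(\A)$-invariant, the period is at most $\|\Phi^\xi\|_\nu$ in absolute value. The map $u\mapsto u^\xi$ is an orthogonal projection, and therefore
\begin{equation}\label{vdceq}
 \|u^\xi\|_\nu\leq\big\|\avg_\q\xi(t_\q)\,t_\q.u\big\|_\nu.
\end{equation}
Let $X=D^\eta$, where $\eta$ is small in terms of $\eta_0$, $\rho$ and $n$. The function $m=1+\pr(F^2)$ is a majorant. Write $\Phi=\Phi_1+\Phi_2+\Phi_3$ by restricting $\Phi$ to the following three $K$-invariant sets:
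$$
 L\text{ special};\qquad L\text{ generic and }F^2>Xm;\qquad L\text{ generic and }F^2\leq Xm.
$$

By Proposition \ref{specialprop} we have $\int_{\rm special}F^2d\mu\ll D^{-\rho}$. Hence $\|\Phi_1\|^2\ll D^{-\rho}$ and, by (\ref{unfoldeq}), $\|\Phi_1\|_\nu^2\ll D^{\varepsilon-\rho}$.

Let $f$ be the restriction of $F$ to the second set. This set occupies a proportion at most $X^{-1}$ of every fiber of the determinant, so $(\pr f)^2\leq X^{-1}m$. Since $|\Phi_2|\leq f$, Lemma \ref{smallsetlemma} and (\ref{vdceq}) give $\|\Phi_2^\xi\|_\nu^2\ll D^\varepsilon X^{-c/2}$.

For $\Phi_3$ we expand the square in (\ref{vdceq}). The terms with $q=q'$ contribute $\ll D^\varepsilon X^{-1}$. For $q\neq q'$ we must bound $\int u\,d\nu$, where
$$
 u=(t.\Phi_3)\,\overline{\Phi_3},\qquad t=t_\q t_{\q'}.
$$
We have $|u|\leq X(m+t.m)$, and $m+t.m$ is a majorant. The $K$-translates of $u$ span a space of dimension $\ll X^{2n}$. Lemma \ref{equilemma}, applied to $u/X$ with the larger parameter $X_0=D^{\eta_0}$, gives
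$$
 \int u\,d\nu-\int u\,d\mu\ll D^\varepsilon X\big(D^{-\rho}+X_0^{-c}+X^nX_0^{-1/8}\big)\ll X^{-1}
$$
by the choice of $\eta$. Temperedness implies $\pr\Phi=0$. Hence $\|\pr\Phi_3\|\leq\|\Phi_1\|+\|\pr f\|\ll X^{-1/2}$. By (\ref{gapeq}) at the prime $q$,
$$
 \int u\,d\mu\ll\|\pr\Phi_3\|^2+X^{-1/2}\ll X^{-1/2}.
$$
Thus $\|\Phi_3^\xi\|_\nu^2\ll X^{-1/2}$. Adding the three estimates proves the theorem.\qed

\section{An application}\label{applicationsec}
We now deduce the subconvex bound. For tempered representations of $G(\Q_v)$ and $H(\Q_v)$, and unit vectors $u$, $u'$ in them, put
$$
 \alpha_v(u,u')=\int_{H(\Q_v)}\langle g.u,u\rangle\,\overline{\langle g.u',u'\rangle}\,dg,
$$
where $K\cap H(\Q_v)$ has volume one. The integral converges absolutely; see \cite{Ha}.

\subsection{Local periods at the ramified primes}
\begin{lemma}\label{locallemma}
 There is $p_0=p_0(n)$ with the following property. Let $p>p_0$ divide $D$, and let $L_{0,p}$ be as in (\ref{planeseq}). If $u$ is fixed by $K_p$ and $u'$ is fixed by $K'=K_p\cap H(\Q_p)$, then $|\alpha_p(u,u')-1|\leq\frac12$.
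\end{lemma}
{\bf Proof:} For $\lambda_1\geq\dots\geq\lambda_{n/2-1}\geq0$, let $g_\lambda\in H(\Q_p)$ act on $L^{(i)}$ by $\diag(\varpi^{\lambda_i},\bar\varpi^{-\lambda_i})$ for $i\geq1$, and trivially on $L^{(0)}$. Let $\iota\in H(\Q_p)$ be the reflection in the line $L^{(0)}\cap e^\perp$. On the span of $L^{(0)}$ it is $x\mapsto-x+2\langle x,e\rangle e$, so it does not preserve $L^{(0)}$. By the Cartan decomposition, the elements $g_\lambda\iota^j$, $j\in\{0,1\}$, represent $K'\backslash H(\Q_p)/K'$.

Put $|\lambda|=\sum\lambda_i$ and $b=\sum(n-2i)\lambda_i$. The double coset of $g_\lambda\iota^j$ has volume $\ll p^b$. Macdonald's formula (see \cite{Cs}) bounds the two tempered spherical coefficients there by
$$
 \ll(1+|\lambda|)^{O(1)}p^{-(b+|\lambda|+j)/2}\qquad\text{and}\qquad\ll(1+|\lambda|)^{O(1)}p^{-b/2}.
$$
All constants depend only on $n$. The double cosets other than $K'$ therefore contribute $\ll\sum_{(\lambda,j)\neq0}(1+|\lambda|)^{O(1)}p^{-(|\lambda|+j)/2}\ll p^{-1/2}$.\qed

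\subsection{The subconvex bound}
Following \cite{BCZ}, we call an automorphic representation of $\GL(r,\A_E)$ \emph{hermitian} if it is an isobaric sum of distinct conjugate self-dual cuspidal representations, each of whose Asai $L$-functions of sign $(-1)^{r+1}$ has a pole at $s=1$. We say that it has \emph{weights} $(a_i)$ if its archimedean parameter is $\bigoplus_i(z/\bar z)^{a_i}$, with $a_i\in\frac{r-1}2+\Z$. If the weights are distinct, the representation is everywhere tempered \cite{Ca}.

Let $\Pi$ and $\Sigma$ be hermitian and tempered, of ranks $n$ and $n-1$. We use the following known results, together with the local and global base change for unitary groups of \cite{Mo} and \cite{KMSW}.
\begin{enumerate}
 \item[(A)] (\cite{BLZZ}, \cite{BCZ}) If $L(\frac12,\Pi\times\Sigma^\vee)\neq0$, there are a hermitian space $V=e^\perp\oplus Ee$ with $Q(e)=1$, and cuspidal representations $\pi_G$ of $\U(V)$ and $\pi_H$ of $\U(e^\perp)$ with base changes $\Pi$ and $\Sigma$, on which the period is non-zero. For factorizable unit vectors and Tamagawa measures,
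 $$
  \Big|\int_{[H]}\Phi\bar\varphi\Big|^2=2^{-\beta}\,\frac{L(\frac12,\Pi\times\Sigma^\vee)\prod_{j=1}^nL(j,\chi^j)}{L(1,\pi_G,{\rm Ad})\,L(1,\pi_H,{\rm Ad})}\ \prod_v\alpha_v^\natural .
 $$
 Here $0\leq\beta\leq2n$ and the $L$-functions are complete. The factor $\alpha_v^\natural$ is the local integral, for the local component of the measure, divided by the local factor of the displayed quotient. For unramified data it is the volume of the hyperspecial subgroup \cite{Ha}.
 \item[(B)] (\cite{BP1}, \cite{BP2}) At each place, among all local spaces $e^\perp\oplus E_ve$ and all members of the given tempered $L$-packets, exactly one pair is distinguished, that is, has a non-zero $H(\Q_v)$-invariant hermitian pairing.
 \item[(C)] (Uniform distinction; see \cite{N}.) Fix a $p$-adic pair of groups and a level. Then every distinguished tempered pair of representations of that level contains unit vectors of bounded level with $\alpha_p\gg1$.
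\end{enumerate}

\begin{theorem}\label{maintheorem}
 Let $n\geq4$ be even. There is $\delta=\delta(n)>0$ with the following property. Let $E$ be an imaginary quadratic field of discriminant $-D$ satisfying (S); by \cite{OAI}, this excludes only finitely many fields. Let $\Pi$ and $\Sigma$ be hermitian representations of $\GL(n,\A_E)$ and $\GL(n-1,\A_E)$ whose conductors have norm at most $B$, and whose weights $(a_i)$ and $(b_j)$ satisfy
 \begin{equation}\label{interlaceeq}
  B\geq a_1>b_1>a_2>\dots>b_{n-1}>a_n\geq-B.
 \end{equation}
 Then
 $$
  L(\tfrac12,\Pi\times\Sigma^\vee)\ll_{n,B}D^{\frac{n(n-1)}4-\delta}.
 $$
\end{theorem}
{\bf Proof:} We may assume that the central value is non-zero. Take $V$, $\pi_G$ and $\pi_H$ from (A). They are distinguished at every place. By (B), we can identify them at a place by exhibiting one distinguished pair in the local packets. Let $\mathcal N$ be the set of primes up to $\max(2,p_0,B)$.

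At infinity, (\ref{interlaceeq}) and the classical branching law give a distinguished pair on the compact groups. Hence $V$ is positive definite. The two representations have bounded dimension, and by Schur orthogonality there are unit vectors with $\alpha_\infty\gg1$.

If $p\notin\mathcal N$ and $p\nmid D$, the distinguished pair is the unramified one. We take a self-dual lattice containing $e$, and spherical vectors.

Let $p\notin\mathcal N$ divide $D$. The local parameters are sums of unramified unitary characters of $E_p^\times$. The only conjugate self-dual ones are the two of order at most $2$, and both are trivial on $\Q_p^\times$. Thus each occurs with even multiplicity in $\Pi_p$, and exactly one occurs with odd multiplicity in $\Sigma_p$. The other characters occur in inverse pairs. Consequently, on the groups attached to (\ref{planeseq}), the packets contain the constituents of unitary principal series with vectors fixed by $K_p$ and by $K_p\cap H(\Q_p)$. By Lemma \ref{locallemma} these constituents form the distinguished pair. We take the lattice (\ref{planeseq}) and the fixed vectors, for which $|\alpha_p|\geq\frac12$.

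For $p\in\mathcal N$ there are finitely many possibilities for $(E_p,V_p,e)$. For each we fix an integral lattice containing $e$. As the conductors are bounded, the local representations have bounded level, and we choose vectors by (C).

These local lattices define a lattice $L_0$ as in Sect.\ \ref{groupsec}. The local vectors define $\Phi\in\pi_G$ and $\varphi\in\pi_H$, and $\Phi$ satisfies ($\Phi1$) and ($\Phi2$). Here $B$ has to be replaced by a larger constant depending only on $B$ and $n$.

The Tamagawa volume of $K\cap H(\A)$ is $\asymp\mass(H)^{-1}$. By temperedness, the local $L$-factors at infinity, at $\mathcal N$ and at the divisors of $D$ contribute $D^{o(1)}$. We also have $L(1,\chi)\gg D^{-\varepsilon}$. The adjoint $L$-functions are products of entire Rankin--Selberg and Asai $L$-functions, which are tempered and have conductor $D^{O(1)}$. So their values at $1$ are $\ll D^\varepsilon$ by the Phragm\'en--Lindel\"of principle. With probability measures, (A) therefore gives
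$$
 |L(\tfrac12,\Pi\times\Sigma^\vee)|\ll D^\varepsilon\,\mass(H)\,\Big|\int_{[H]}\Phi\bar\varphi\Big|^2.
$$
The assertion follows from Lemma \ref{masslemma} i) and Theorem \ref{periodtheorem}.\qed

\subsection{Class group twists and Siegel modular forms}
Let $\pi$ and $\tau$ be cuspidal representations of general linear groups over $\Q$, with base changes $\pi_E$ and $\tau_E$. For an ideal class character $\Lambda$ of $E$ with theta series $\theta_\Lambda$, put $L(s,\pi\times\tau\times\theta_\Lambda)=L(s,\pi_E\times(\tau_E\otimes\Lambda))$.

\begin{corollary}\label{twistcor}
 Let $\pi$ be a symplectic cuspidal representation of $\GL(n,\A)$, $n\geq4$, and let $\tau$ be a self-dual cuspidal representation of $\GL(n-1,\A)$. Assume that their archimedean parameters, restricted to $\C^\times$, have weights that interlace as in (\ref{interlaceeq}). Then, for all $E$ satisfying (S) and all ideal class characters $\Lambda$ of $E$,
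 $$
  L(\tfrac12,\pi\times\tau\times\theta_\Lambda)\ll_{\pi,\tau}D^{\frac{n(n-1)}4-\delta}.
 $$
\end{corollary}
{\bf Proof:} For all but finitely many $E$, the base changes are cuspidal, and their conductors are bounded. The poles of $L(s,\pi,\bigwedge^2)$ and $L(s,\tau,\Sym^2)$ show that they are hermitian. Twisting by $\Lambda$ preserves all of this, because $\Lambda$ is unramified and is trivial on $\A^\times$ and at infinity. Apply Theorem \ref{maintheorem} with $\Pi=\pi_E$ and $\Sigma=\tau_E\otimes\Lambda^{-1}$.\qed

\medskip
{\bf Example:} Let $\mathbf F$ be a scalar- or vector-valued cuspidal Siegel eigenform for $\SSp(4,\Z)$ that generates the lowest weight representation $\mathcal E(l,l')$ of \cite{PS}, with $l'\geq3$. Assume that $\mathbf F$ is of general type, so that its spinor transfer to $\GL(4)$ is cuspidal \cite{A}. The weights of the transfer are $\pm\frac{l+l'-3}2$ and $\pm\frac{l-l'+1}2$. Let $f$ be an elliptic cuspidal eigenform of level one and weight $k$, with $l-l'+1<2k-2<l+l'-3$. Then
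$$
 L(\tfrac12,\mathbf F\times\Sym^2f\times\theta_\Lambda)\ll_{\mathbf F,f}D^{3-\delta}.
$$
This $L$-function has degree $24$ and conductor $D^{12}$.

\medskip
{\bf Example:} Let $f$ and $g$ be non-CM newforms of the same even weight, with trivial characters. Their symmetric powers are cuspidal by \cite{NT}, and the weights of $\Sym^{n-1}f$ and $\Sym^{n-2}g$ interlace. So Corollary \ref{twistcor} applies to $L(s,\Sym^{n-1}f\times\Sym^{n-2}g\times\theta_\Lambda)$ for every even $n\geq4$.

\end{document}
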